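\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[theo]{Remark}
\numberwithin{equation}{section}

\def\R{\mathbb R}
\def\C{\mathbb C}
\def\D{\mathbb D}
\def\H{\mathcal H}
\def\M{\mathcal M}
\def\A{\mathcal A}
\def\dbar{\overline\partial}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\re}{Re}

\title{An elementary proof of improved Painlev\'e removability for quasiregular mappings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Astala, Clop, Mateu, Orobitg and Uriarte-Tuero proved that for $K>1$, compact sets of $\sigma$-finite Hausdorff $\frac{2}{K+1}$-measure are removable for bounded $K$-quasiregular mappings. Their argument rests on David's solution of Vitushkin's conjecture and on Tolsa's semiadditivity of analytic capacity. We give a short proof that needs neither. The main step is to blow up a bounded analytic function together with its square and its cube, and then to apply Liouville's theorem. This also gives an elementary proof that purely unrectifiable compact sets of $\sigma$-finite length have zero analytic capacity.
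\end{abstract}

\section{Introduction}

Let $\Omega\subset\C$ be open and $K\geq1$. A function $f\in W^{1,2}_{loc}(\Omega)$ is \emph{$K$-quasiregular} if
$$|\dbar f|\leq k\,|\partial f|\quad\text{a.e.},\qquad k=\frac{K-1}{K+1},$$
and \emph{$K$-quasiconformal} if it is also a homeomorphism. A compact set $E$ is \emph{$K$-removable} if, whenever $\Omega\supset E$ is open, all bounded $K$-quasiregular functions on $\Omega\setminus E$ extend $K$-quasiregularly to $\Omega$. Astala \cite{A} showed that the critical dimension for this property is
$$d=\frac{2}{K+1}=1-k.$$
At that dimension, Astala, Clop, Mateu, Orobitg and Uriarte-Tuero obtained the following result \cite[Theorem 1.2]{ACMOU}.

\begin{theo}\label{main}
If $K>1$, every compact set $E\subset\C$ of $\sigma$-finite $\H^{\frac{2}{K+1}}$-measure is $K$-removable.
\end{theo}

The proof in \cite{ACMOU} has three steps. A $K$-quasiconformal image of $E$ has $\sigma$-finite length. It is also purely unrectifiable, because rectifiable sets cannot be compressed to dimension $d$. Finally, such sets are removable for bounded analytic functions, by the next theorem.

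\begin{theo}\label{analytic}
Let $X\subset\C$ be compact and of $\sigma$-finite length. If there is a nonconstant bounded analytic function on $\C\setminus X$, then $X$ contains a rectifiable set of positive length.
\end{theo}

Nearly all the depth lies in this last step. For finite length, Theorem \ref{analytic} is due to David \cite{D}, whose proof uses curvature of measures and a nonhomogeneous $T(b)$ theorem. The $\sigma$-finite case then follows from Tolsa's semiadditivity theorem \cite{T1}. (A different approach to subadditivity, through theta functions, appears in the recent preprint \cite{S}.) Tolsa and Uriarte-Tuero \cite{TU} later deduced Theorem \ref{main} from a sharp estimate for Riesz capacities, using the main result of \cite{T1} and a corona construction.

We keep the three steps of \cite{ACMOU} and prove each of them, including Theorem \ref{analytic}, by classical means. The idea behind Theorem \ref{analytic} is as follows. Suppose $X$ has finite length and $F$ is bounded and analytic off $X$. The same is then true of $F^2$ and $F^3$, so the three distributions $\dbar F^n$ have bounded densities with respect to length on $X$. In a blow-up $G$ of $F$ at a typical point, these densities become constants. Hence a quadratic polynomial in $G$ is entire and bounded, and $G$ takes at most two values. This forces a nonconstant $G$ to be a jump across a line. The cube shows that the size of the jump and the direction of the line are the same in all such blow-ups, and we obtain a tangent line. A short compactness argument reduces $\sigma$-finite length to finite length.

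We have not found these two arguments in the literature, but the first has relatives. Mattila \cite{M1} used blow-ups to prove that certain sets have zero analytic capacity. Squares of Cauchy transforms appear in the study of reflectionless measures \cite{MPV,JN}. De Lellis, Otto and Westdickenberg \cite{DOW} obtain rectifiability for conservation laws by blowing up several nonlinear functions of a solution at once. Earlier work on the two quasiconformal steps is credited where it is used.

Section 2 shows that the images of $E$ have $\sigma$-finite length, and Section 3 treats the compression of rectifiable sets. Section 4 proves Theorem \ref{analytic} independently of any quasiconformal theory, and then Theorem \ref{main}. Beyond standard real and complex analysis, we quote only the classical facts labelled (Q1)--(Q3) and (G1)--(G4) below.

\section{Distortion of Hausdorff measure}

From now on $K>1$. Disks $D(x,r)$ are open, $tD(x,r)=D(x,tr)$, and $\D=D(0,1)$. We write $|\cdot|$ for Lebesgue measure, and call $\H^1$ length. For $w\in L^1_{loc}(\C)$ and a disk $B$, put
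$$\omega(w,B)=\inf_{c\in\C}\frac1{|B|}\int_B|w-c|,\qquad \|w\|_*=\sup_B\omega(w,B).$$
A quasiconformal map of $\C$ is \emph{principal} if it is conformal near $\infty$ and equals $z+O(1/z)$ there. For (Q1) and (Q2) below see \cite[Chapters 2, 3 and 5]{AIM}.

\begin{itemize}
\item[(Q1)] \emph{Quasisymmetry.} If $\phi:\C\to\C$ is $K$-quasiconformal and $|x-y|\leq t|x-z|$, then $|\phi(x)-\phi(y)|\leq C(K,t)|\phi(x)-\phi(z)|$.
\item[(Q2)] \emph{The Beltrami equation.} If $\|\mu\|_\infty\leq1$ and $\lambda\in\D$, the equation $\dbar\phi=\lambda\mu\,\partial\phi$ has a unique quasiconformal solution $\phi_\lambda:\C\to\C$ fixing $0$ and $1$. If $\mu$ vanishes off $\D$, one may take the principal solution instead, and then $|\phi_\lambda(R\D)|\leq\pi R^2$ for $R\geq1$ by the area theorem. In both cases $\phi_\lambda(z)$ is holomorphic in $\lambda$. Every $W^{1,2}_{loc}$ solution on an open set is an analytic function of $\phi_\lambda$.
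\item[(Q3)] \emph{Reimann's theorem} \cite{R}. If $h:\C\to\C$ is $K$-quasiconformal, then $\|w\circ h\|_*\leq C(K)\|w\|_*$.
\item[(G1)] \cite[Theorem 6.2]{M2} If $S$ is a Borel set of finite length, then $\limsup_{r\to0}\H^1(S\cap D(x,r))/2r$ is at most $1$ for $\H^1$-a.e.\ $x\in S$, and is $0$ for $\H^1$-a.e.\ $x\notin S$.
\item[(G2)] \cite[Theorem 8.13]{M2} The length of a Borel set is the supremum of the lengths of its compact subsets of finite length.
\end{itemize}

The goal of this section is the following estimate.

\begin{theo}\label{measure}
Let $\phi$ be a principal $K$-quasiconformal map, conformal outside $\overline\D$. For every Borel set $E\subset\D$,
$$\H^1(\phi(E))\leq C(K)\,\H^d(E)^{\frac{K+1}{2K}}.$$
In particular, if $E$ has $\sigma$-finite $\H^d$-measure, then $\phi(E)$ has $\sigma$-finite length.
\end{theo}

The inequality is due to Tolsa \cite{T2,ACTUV}, and the last assertion to \cite{ACMOU}. Our proof is a direct form of the factorization and $BMO$ argument of \cite{ACMOU}, with no capacities. It needs two lemmas. The first is the covering estimate of Harvey and Polking \cite{HP}, as used by Kaufman \cite{K}. It will serve again in Section 4.

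\begin{lem}\label{cover}
Let $w\in L^1_{loc}(\C)$ be analytic off a compact set $X$, and let $\xi\in C_c^\infty(\C)$. If finitely many disks $B_j=D(x_j,r_j)$ cover $X\cap\supp\xi$, then
$$|\langle\dbar w,\xi\rangle|\leq C\sum_j r_j\,\omega(w,2B_j)\,\sup_{2B_j}\big(|\xi|+r_j|\nabla\xi|\big).$$
\end{lem}

\begin{proof}
Order the disks so that $r_1\geq r_2\geq\cdots$. Put $\theta_0=0$ and
$$\theta_j(z)=\min\{1,(2-|z-x_j|/r_j)_+\},\qquad \eta_j=\max_{i\leq j}\theta_i-\max_{i<j}\theta_i\qquad(j\geq1).$$
Then $0\leq\eta_j\leq1$, and $\eta_j$ is $2/r_j$-Lipschitz and vanishes off $2B_j$. Also $\sum\eta_j=1$ on $\bigcup B_j$, so $\xi(1-\sum\eta_j)$ has compact support in $\C\setminus X$. Thus, for any constants $c_j$,
$$\int w\,\dbar\xi=\sum_j\int (w-c_j)\,\dbar(\xi\eta_j),$$
and the estimate follows.
\end{proof}

The second lemma is the Harnack argument of Astala \cite{A}.

\begin{lem}\label{harnack}
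Let $a_1,\dots,a_N$ be zero-free holomorphic functions on $\D$ with $\sum|a_j|^2\leq1$. Then
$$\sum_j|a_j(k)|\leq\Big(\sum_j|a_j(0)|^d\Big)^{\frac{K+1}{2K}}.$$
\end{lem}

\begin{proof}
Put $\Sigma=\sum|a_j(k)|$, $\Sigma_0=\sum|a_j(0)|^d$, $p_j=|a_j(k)|/\Sigma$ and $H=-\sum p_j\log p_j$. Jensen's inequality gives $-\sum p_j\log t_j\geq H-\log\sum t_j$ for all $t_j>0$. Hence the harmonic function
$$v(\lambda)=-H-\sum_j p_j\log|a_j(\lambda)|^2$$
is nonnegative. As $2/d=K+1$, the same inequality gives $v(0)\geq KH-(K+1)\log\Sigma_0$, while $v(k)=H-2\log\Sigma$. Harnack's inequality $v(0)\leq Kv(k)$ now yields $2K\log\Sigma\leq(K+1)\log\Sigma_0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{measure}]
Assume $\H^d(E)<\infty$. By (G2) we may suppose that $E$ is compact and that $\phi(E)$ has finite length. By (G1), there are $\delta>0$ and a Borel subset of $\phi(E)$, carrying at least half of its length, whose length measure $\sigma$ satisfies
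$$\sigma(D(x,r))\leq6r\qquad(x\in\C,\ r\leq\delta).$$
It suffices to bound $\sigma(\C)$. Let $u(z)=\int(z-\zeta)^{-1}d\sigma(\zeta)$.

\medskip\noindent{\bf Step 1.}
If a finite measure $\tau$ satisfies $\tau(D(x,r))\leq Mr$ for all $x$ and $r$, its Cauchy transform has $BMO$ norm at most $CM$. Indeed, on $B=D(x,r)$ the transform of $\tau|_{2B}$ has mean modulus at most $C\tau(2B)/r$, and the rest oscillates by at most $Cr\int_{\C\setminus2B}|\zeta-x|^{-2}d\tau\leq CM$.

In particular $u\in BMO$. Moreover, for any $y\in\C$, the transform of $\sigma|_{D(y,\delta)}$ has norm at most an absolute constant, and it differs from $u$ on $D(y,\delta/2)$ by a function with Lipschitz constant at most $4\sigma(\C)/\delta^2$. By (Q3), there is thus $\varepsilon_0=\varepsilon_0(\sigma,\delta)>0$ such that, for every $K^2$-quasiconformal $h:\C\to\C$ and every disk $B$,
\begin{equation}\label{localbmo}
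\diam h(B)\leq\varepsilon_0\quad\Longrightarrow\quad\omega(u\circ h,B)\leq C(K).
\end{equation}

\noindent{\bf Step 2.}
Given a small $\varepsilon>0$, the Vitali covering lemma provides finitely many disjoint disks $D_j=D(z_j,r_j)\subset\D$ with
$$E\subset V:=\bigcup_j3D_j,\qquad r_j<\varepsilon,\qquad\sum_j r_j^d\leq\H^d(E)+\varepsilon.$$
Let $\mu$ be the Beltrami coefficient of $\phi$, and let $g_\lambda$ be the principal map with coefficient $(\lambda/k)\mu\chi_{\C\setminus V}$. Each $g_\lambda$ is conformal on $V$. So the functions $a_j(\lambda)=r_jg_\lambda'(z_j)$ are holomorphic and zero-free, $a_j(0)=r_j$, and
$$\pi\sum_j|a_j(\lambda)|^2\leq\sum_j|g_\lambda(D_j)|\leq|g_\lambda(\D)|\leq\pi.$$
Write $g=g_k$ and $\rho_j=2\diam g(3D_j)$. The Schwarz lemma, applied to $g^{-1}$, gives $\dist(g(z_j),\partial g(D_j))\leq|a_j(k)|$. Hence $\rho_j\leq C(K)|a_j(k)|$ by (Q1), and Lemma \ref{harnack} gives
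\begin{equation}\label{radii}
\sum_j\rho_j\leq C(K)\big(\H^d(E)+\varepsilon\big)^{\frac{K+1}{2K}}.
\end{equation}

\noindent{\bf Step 3.}
The map $h=\phi\circ g^{-1}$ is principal, $K^2$-quasiconformal, and conformal off $g(\overline V)$. Since $\supp\sigma\subset h(g(V))$, the function $w=u\circ h$ is analytic off $g(\overline V)$, and $zw(z)\to\sigma(\C)$ as $z\to\infty$.

The disks $B_j=D(g(z_j),\rho_j)$ cover $g(\overline V)$. By (Q1), $\diam h(2B_j)\leq C(K)\diam\phi(3D_j)$, and this is at most $\varepsilon_0$ for all $j$ once $\varepsilon$ is small. Apply Lemma \ref{cover} with $\xi=1$ on a large disk containing every $2B_j$. By \eqref{localbmo},
$$\pi\sigma(\C)=|\langle\dbar w,\xi\rangle|\leq C(K)\sum_j\rho_j.$$
Now use \eqref{radii} and let $\varepsilon\to0$.
\end{proof}

\begin{rem}
For compact $E$, the same proof gives the estimate $\M^1(\phi(E))\leq C(K)\M^d(E)^{\frac{K+1}{2K}}$ for Hausdorff contents \cite[Theorem 1.1]{ACMOU}. Take for $\sigma$ a Frostman measure on $\phi(E)$. Then \eqref{localbmo} holds for all disks, so the $D_j$ need not be small. They can be chosen inside $4\D$, and Lemma \ref{harnack} applies to $a_j/4$.
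\end{rem}

\section{Compression of rectifiable sets}

A set is \emph{rectifiable} if countably many Lipschitz curves cover all of it except a set of zero length. We use two basic facts \cite[Theorems 15.19 and 15.21]{M2}.

\begin{itemize}
\item[(G3)] Let $S$ be a Borel set of finite length. Suppose that for $\H^1$-a.e.\ $x\in S$, length on $(S-x)/r$ converges weakly, as $r\to0$, to a positive multiple of length on a line through $0$. Then $S$ is rectifiable.
\item[(G4)] For every $\delta>0$, a rectifiable set of positive length meets some rotated graph of a $\delta$-Lipschitz function in a set of positive length.
\end{itemize}

The next bound is due to Hirviniemi, Prause and Saksman \cite{HPS}, who prove it for all subsets of $\R$ of dimension one; see also \cite{PS}. We follow them in applying the Schwarz lemma to a function with a double zero. They obtain that zero from dimension bounds for quasicircles. For sets of positive length it comes simply from the fact that increments over adjacent intervals add up.

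\begin{theo}\label{line}
If $\psi:\C\to\C$ is $K$-quasiconformal and $A\subset\R$ has positive length, then $\dim\psi(A)\geq1-k^2$.
\end{theo}

\begin{proof}
We may assume that $A\subset[0,1)$ and that $\psi$ fixes $0$ and $1$. By (Q2), $\psi$ lies in a holomorphic family $\psi_\lambda$, $\lambda\in\D$, of quasiconformal maps fixing $0$ and $1$, with $\psi_0=\mathrm{id}$ and $\psi_k=\psi$. For a dyadic interval $I=[s,t)\subset[0,1)$ put
$$a_I(\lambda)=\psi_\lambda(t)-\psi_\lambda(s)\neq0.$$
Let $I_n(x)$ be the dyadic interval of length $2^{-n}$ containing $x$. For $n\geq1$, define the holomorphic function $g_n=g_{n,x}$ on $\D$ by
$$a_{I_n(x)}(\lambda)=2^{-ng_n(\lambda)},\qquad g_n(0)=1.$$

The disks having the intervals of one generation as diameters are disjoint and lie in $\D$. Comparing the areas of their images and using (Q1), we get
\begin{equation}\label{area}
\int_0^1 2^{n(1-2\re g_{n,x}(\lambda))}\,dx=\sum_{|I|=2^{-n}}|a_I(\lambda)|^2\leq C_\rho,\qquad|\lambda|\leq\rho<1.
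\end{equation}
In particular $\re g_n$ is locally bounded below, uniformly in $n$, so $(g_n)$ is a normal family for every $x$. Divide \eqref{area} by $n^2$ and sum over $n$. It follows that for a.e.\ $x$, we have $\liminf_n\re g_n(\lambda)\geq1/2$ for all $\lambda$ in a countable dense subset of $\D$.

If $J_1,J_2$ are the halves of $I$, then $a_I=a_{J_1}+a_{J_2}$. Therefore $M_n(x)=2^na'_{I_n(x)}(0)$ is a dyadic martingale. Its increments are
$$M_{n+1}(x)-M_n(x)=2\,\big(a_{I_{n+1}(x)}/a_{I_n(x)}\big)'(0).$$
They are uniformly bounded, by Cauchy's estimate, because (Q1) bounds the quotient on $|\lambda|\leq1/2$. The strong law of large numbers for martingales with bounded increments now gives $g_n'(0)=-M_n(x)/(n\log2)\to0$ for a.e.\ $x$.

So for a.e.\ $x$, every subsequential limit $g$ of $(g_n)$ satisfies $g(0)=1$, $g'(0)=0$ and $\re g\geq1/2$. The function $1-1/g$ is then bounded by $1$ and vanishes to second order at $0$. By the Schwarz lemma $|1-1/g(k)|\leq k^2$, whence $|g(k)|\leq1/(1-k^2)$.

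Fix $0<\alpha<1-k^2$. By what we have shown, there are $n_0$ and $A'\subset A$ of positive length such that $2^{-n}\leq|a_{I_n(x)}(k)|^\alpha$ for all $x\in A'$ and $n\geq n_0$. If $x,y\in A'$ are distinct and close, choose $n$ with $2^{-n}\leq|x-y|<2^{1-n}$. Then (Q1) gives
$$|x-y|\leq2\,|a_{I_n(x)}(k)|^\alpha\leq C\,|\psi(x)-\psi(y)|^\alpha.$$
Hence $\H^\alpha(\psi(A'))>0$.
\end{proof}

\begin{coro}\label{rect}
If $\psi:\C\to\C$ is $K$-quasiconformal and $R$ is a rectifiable set of positive length, then $\dim\psi(R)\geq1-k^2>d$.
\end{coro}

\begin{proof}
By (G4), $R\supset L(A)$ for some $A\subset\R$ of positive length and some map $L(x+iy)=e^{i\vartheta}(x+iy+i\ell(x))$, where $\ell:\R\to\R$ is $\delta$-Lipschitz. The map $L$ is $(1+\delta)^2$-quasiconformal. Apply Theorem \ref{line} to $\psi\circ L$ and let $\delta\to0$. Finally, $1-k^2>1-k$ because $K>1$.
\end{proof}

\section{Painlev\'e theorems}

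For a compact set $X$ of $\sigma$-finite length, let $\A(X)$ be the algebra of functions in $L^\infty(\C)$ that are analytic off $X$. Such an $X$ has zero area. For $F\in\A(X)$ define
$$S(F)=\Big\{x\in\C:\ \limsup_{r\to0}\omega(F,D(x,r))>0\Big\}.$$
Since $\omega(F,D(x,r))$ is continuous in $(x,r)$, this is a Borel subset of $X$. Also $S(F^n)\subset S(F)$, since $z^n$ is Lipschitz on bounded sets.

We begin with a version of the classical arguments of Painlev\'e and Besicovitch \cite{B}.

\begin{lem}\label{painleve}
Let $F\in\A(X)$, and let $S\supset S(F)$ be a Borel set of finite length. Then $\dbar F=b\,\H^1|_S$ for a bounded Borel function $b$. In particular, $F$ is constant if $\H^1(S(F))=0$.
\end{lem}

\begin{proof}
Fix $\xi\in C_c^\infty(\C)$ and $\varepsilon>0$. All disks below have radius less than $\varepsilon$. First cover $S\cap\supp\xi$ by disks whose radii sum to at most $\H^1(S\cap\supp\xi)+\varepsilon$.

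Next write $X\setminus S=\bigcup_{n\geq1}Y_n$ with $Y_n$ Borel and of finite length, and put $\varepsilon_n=2^{-n}\varepsilon/(1+\H^1(Y_n))$. Split $Y_n$ into disjoint Borel sets $Y_{n,m}$, $m\geq1$, such that $\omega(F,D(x,r))\leq\varepsilon_n$ for $x\in Y_{n,m}$ and $r\leq1/m$. Cover $Y_{n,m}$ by disks centered on it, with radii less than $1/(2m)$ that sum to at most $\H^1(Y_{n,m})+2^{-m}$. Over all these disks $B$, of radii $r_B$, we have $\sum r_B\,\omega(F,2B)\leq\varepsilon$.

Together the two families cover the compact set $X\cap\supp\xi$. Apply Lemma \ref{cover} to a finite subcover and let $\varepsilon\to0$ to obtain
$$|\langle\dbar F,\xi\rangle|\leq C\,\|F\|_\infty\|\xi\|_\infty\,\H^1(S\cap\supp\xi).$$
Thus $\dbar F$ is a measure, and $|\dbar F|\leq C\|F\|_\infty\H^1|_S$ on open sets, hence on all Borel sets. The last assertion follows from the theorems of Weyl and Liouville.
\end{proof}

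The next result is the main step of the paper.

\begin{theo}\label{blowup}
If $F\in\A(X)$ and $S(F)$ has finite length, then $S(F)$ is rectifiable.
\end{theo}

\begin{proof}
Let $S=S(F)$ and $\nu=\H^1|_S$. By Lemma \ref{painleve},
$$\dbar(F^n)=b_n\nu,\qquad n=1,2,3,$$
with bounded $b_n$. By (G1) and the differentiation theorem for Radon measures, $\nu$-a.e.\ $x\in S$ satisfies
\begin{equation}\label{typical}
\nu(D(x,r))=O(r),\qquad\int_{D(x,r)}|b_n-b_n(x)|\,d\nu=o(r)\qquad(n=1,2,3)
\end{equation}
as $r\to0$. Fix such a point, and put
$$\beta_n=b_n(x),\qquad F_r(z)=F(x+rz),\qquad\nu_r(A)=\nu(x+rA)/r.$$
Then $\dbar(F_r^n)=b_n(x+r\,\cdot)\,\nu_r$. We shall verify the condition in (G3) at $x$.

\medskip\noindent{\bf Step 1: compactness.}
The measures $\nu_r$ are locally uniformly bounded. For $\xi\in C_c^\infty(\C)$ we have $\xi F_r=\frac1{\pi z}*\dbar(\xi F_r)$, where the measures $\dbar(\xi F_r)$ have bounded mass and lie in a fixed disk. Since $1/z\in L^1_{loc}$, the Kolmogorov--Riesz criterion shows that the functions $\xi F_r$ are precompact in $L^1$.

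So every sequence $r_i\to0$ has a subsequence along which $F_{r_i}\to G$ in $L^1_{loc}$ and $\nu_{r_i}\to\tau$ weakly. Call $(G,\tau)$ a \emph{blow-up}. The $F_r$ are uniformly bounded, so $G$ is bounded and $F_{r_i}^n\to G^n$ in $L^1_{loc}$. By \eqref{typical},
\begin{equation}\label{powers}
\dbar(G^n)=\beta_n\tau,\qquad n=1,2,3.
\end{equation}
Because $x\in S(F)$, some blow-up has $G$ nonconstant. For that one $\dbar G\neq0$, by Liouville's theorem. Hence $\beta_1\neq0$, and at least one blow-up has $\tau\neq0$.

\medskip\noindent{\bf Step 2: the blow-ups are parallel lines.}
Let $(G,\tau)$ be any blow-up with $\tau\neq0$. By \eqref{powers}, $G$ is nonconstant and
$$\dbar(\beta_1G^2-\beta_2G)=0.$$
So $\beta_1G^2-\beta_2G$ is a bounded entire function, hence a constant. It follows that $G=q+(p-q)\chi_P$ a.e., for two numbers $p\neq q$ and a measurable set $P$. Now \eqref{powers} reads
$$(p^n-q^n)\,\dbar\chi_P=\beta_n\tau,\qquad n=1,2,3.$$
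Thus $p+q=\beta_2/\beta_1$ and $p^2+pq+q^2=\beta_3/\beta_1$, and consequently
$$(p-q)^2=4\beta_3/\beta_1-3(\beta_2/\beta_1)^2.$$
After interchanging $p$ and $q$ if necessary, the number $e=2\beta_1/(p-q)\neq0$ is therefore the same for all these blow-ups. Identifying $\R^2$ with $\C$, we have
$$\nabla\chi_P=2\dbar\chi_P=e\,\tau,\qquad\tau\geq0.$$
So $\chi_P$ is constant in the direction $ie$ and nondecreasing in the direction $e$. That is, $P$ is a half-plane bounded by a line $L$ perpendicular to $e$, and $\tau=|e|^{-1}\H^1|_L$.

\medskip\noindent{\bf Step 3: only one line occurs.}
Put $\theta(r)=|e|\,\nu(D(x,r))/2r$. Suppose $\nu_{r_i}\to\tau$. Since $\tau$ gives no mass to circles,
\begin{equation}\label{theta}
\theta(sr_i)\to\sqrt{(1-t^2/s^2)_+}\qquad\text{for every }s>0,
\end{equation}
where $t=\dist(0,L)$ if $\tau\neq0$, and $t=\infty$ if $\tau=0$. Some blow-up has $t<\infty$, so $\theta(r)\geq1/2$ for arbitrarily small $r$. Moreover, there is $r_0>0$ such that
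$$r\leq r_0,\quad\theta(r)\geq1/2\quad\Longrightarrow\quad\theta(2r)\geq1/2.$$
Otherwise a sequence of counterexamples $r_i\to0$ would give a blow-up with $t<1$, and then \eqref{theta} would give $\lim\theta(2r_i)\geq\sqrt3/2$.

Given $r\leq r_0$, start from a smaller radius at which $\theta\geq1/2$, and double it until it lies in $(r/2,r]$. This shows that $\theta(r)\geq1/4$. Taking $s$ small in \eqref{theta}, we see that every blow-up has $t=0$. Hence $\nu_r\to|e|^{-1}\H^1|_{ie\R}$ as $r\to0$, and (G3) applies.
\end{proof}

Theorem \ref{analytic} for sets of finite length is already a consequence of Lemma \ref{painleve} and Theorem \ref{blowup}. For the general case we cut away all of $S(F)$ except a piece of finite length. Call an open set \emph{admissible} if it is a union of at most countably many disks, centered on $X$, whose radii have a finite sum.

\begin{lem}\label{isolate}
Let $X$ be compact and of $\sigma$-finite length, and let $S\subset X$ have positive length. Then $0<\H^1(S\setminus U)<\infty$ for some admissible set $U$, possibly empty.
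\end{lem}

\begin{proof}
Suppose not, and write $X=\bigcup_{n\geq1}Y_n$ with $\H^1(Y_n)<\infty$. We construct increasing admissible sets $U_n$ with $Y_n\subset U_n$ and $\H^1(S\setminus U_n)=\infty$, starting from $U_0=\emptyset$.

Assume $U_{n-1}$ has been chosen. For each $m$, cover $Y_n$ by an admissible set $V_m$ whose radii are less than $1/m$ and sum to at most $\H^1(Y_n)+1$. Then $\bigcap_mV_m$ has finite length. So for some $m$ the set $(S\setminus U_{n-1})\setminus V_m$ has positive length, and by our supposition its length is infinite. Put $U_n=U_{n-1}\cup V_m$.

The increasing open sets $U_n$ cover $X$, but none of them contains $S$. This contradicts the compactness of $X$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{analytic}]
Let $F\in\A(X)$ be nonconstant. By Lemma \ref{painleve}, $S(F)$ has positive length. By Lemma \ref{isolate}, there is an admissible $U=\bigcup D_j$ such that $Z=S(F)\setminus U$ has positive and finite length. Put
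$$\Gamma=\bigcup_j\partial D_j,\qquad\widetilde F=F\chi_{\C\setminus U}.$$
The set $\Gamma$ is rectifiable and has finite length. The set $X\cup\Gamma$ is compact, since the $D_j$ are centered on $X$ and have summable radii. Off $X\cup\Gamma$ the function $\chi_U$ is locally constant, so $\widetilde F\in\A(X\cup\Gamma)$.

Let $x\notin U$. A circle centered at $x$ that misses $\Gamma$ also misses $U$. Otherwise it would lie inside some $D_j$, and so would its center. The radii $s<r$ for which $\partial D(x,s)$ meets $\Gamma$ form a set of measure at most $\H^1(\Gamma\cap D(x,r))$. Therefore
$$|U\cap D(x,r)|\leq2\pi r\,\H^1(\Gamma\cap D(x,r)).$$
By (G1), the right side is $o(r^2)$ for $\H^1$-a.e.\ $x\notin U\cup\Gamma$. Such a point belongs to $S(\widetilde F)$ exactly when it belongs to $S(F)$. Also, $S(\widetilde F)$ does not meet $U$. Thus $S(\widetilde F)$ and $Z$ differ only by a subset of $\Gamma$ and a set of zero length.

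In particular $S(\widetilde F)$ has finite length, so it is rectifiable by Theorem \ref{blowup}. Hence $Z\subset X$ is rectifiable too.
\end{proof}

It remains to put the three steps together.

\begin{proof}[Proof of Theorem \ref{main}]
Let $f$ be bounded and $K$-quasiregular on $\Omega\setminus E$. After scaling and shrinking $\Omega$, we may assume $E\subset\Omega\subset\D$. Put $\mu=\dbar f/\partial f$ at the points of $\Omega\setminus E$ where $\partial f\neq0$, and $\mu=0$ elsewhere. Let $\phi$ be the principal map with coefficient $\mu$, and let $X=\phi(E)$. By (Q2), $F=f\circ\phi^{-1}$ is bounded and analytic on $\phi(\Omega)\setminus X$.

By Theorem \ref{measure}, $X$ has $\sigma$-finite length. Since $\dim E\leq d$, Corollary \ref{rect} applied to $\phi^{-1}$ shows that $X$ contains no rectifiable set of positive length. By Theorem \ref{analytic}, every bounded analytic function on $\C\setminus X$ is therefore constant.

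Cauchy's formula splits $F$ as $F_1+F_2$, with $F_1$ analytic on $\phi(\Omega)$ and $F_2$ analytic on $\C\setminus X$ and vanishing at infinity. Near $X$ both $F$ and $F_1$ are bounded, so $F_2$ is bounded. Hence $F_2=0$, and $F_1\circ\phi$ is a $K$-quasiregular extension of $f$ to $\Omega$.
\end{proof}

\end{document}
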